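\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}[section]
\newtheorem{Thm}{Theorem}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\def\obs{\medskip\noindent{\bf Remark: }}
\def\cC{\mathcal C}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cA{\mathcal A}
\def\bU{\mathbf U}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\tp{\mathrm{top}}
\def\ep{\varepsilon}
\def\pt#1{\langle #1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{The Center of the Category of Finite Dimensional\\ Representations of a Quantum Affine Algebra}
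\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

In this paper we compute the center $Z(\cC)$, that is, the algebra of endomorphisms of the identity functor, for the category $\cC$ of finite dimensional representations of an untwisted quantum affine algebra $U_q(\widehat{\mathfrak g})$. Here $q$ is any nonzero element of any algebraically closed field $k$, and $U_q(\widehat{\mathfrak g})$ is Lusztig's form with divided powers. The answer is a Harish-Chandra isomorphism between $Z(\cC)$ and the algebra of functions on an explicit formal group.

To know the blocks of $\cC$ is to know the idempotents of $Z(\cC)$. For $k=\C$ and $|q|<1$, Etingof and Moura \cite{EM} showed that the blocks are classified by elliptic central characters. Chari and Moura \cite{CM2} labeled them by the quotient of the $\ell$-weight lattice by the $\ell$-root lattice, for $q$ not a root of unity; they treated $q=1$ in \cite{CM1}. Jakeli\'c and Moura \cite{JM} extended this to complex roots of unity of odd order prime to the lacing number. For $q$ an indeterminate, Kashiwara, Kim, Oh and Park \cite{KKOP} described the blocks in all affine types, including the twisted ones, which we do not consider. We know of no earlier description of the center beyond its idempotents.

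The paper is organized in the following way.

Sections 1 and 2 fix the notation for centers and for the category $\cC$.

In Section 3, we introduce the formal group
$$\Gamma(R)=\Div(R)^I/\,C(\tau)\Div(R)^I .$$
Here $R$ is a finite dimensional local $k$-algebra, $\Div(R)$ is the group of relative divisors on the multiplicative group over $R$, $I$ is the set of nodes of the Dynkin diagram of $\mathfrak g$, $\tau$ is translation by $q$, and $C(\tau)$ is the quantum Cartan matrix. We prove

\begin{Thm}\label{T1}
For all $\mathfrak g$, $k$ and $q$, the action on highest weight spaces gives an isomorphism $Z(\cC)\cong\cO(\Gamma)$.
\end{Thm}

In particular, the blocks are labeled by $\Gamma(k)$, also at roots of unity of even order and in positive characteristic. All blocks have the same center. In characteristic zero it is $k$ if $q$ is a root of unity and all the matrices $C(q^s)$ are invertible. Otherwise it is a power series ring in infinitely many variables.

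In Section 4, we establish the facts about Drinfeld generators that we need.

In Section 5, we construct the map of Theorem \ref{T1} and show that it is surjective.

In Section 6, we show that it is injective. This is the main difficulty: since $\cC$ is not semisimple, a nonzero central element might a priori kill all highest weight modules.

In Section 7, we return to the setting of \cite{EM}. There the square of the R-matrix is used to attach to the fundamental representation $V_i$ an endomorphism $\xi_i(w)$ of the identity functor, elliptic in $w$. The main theorem of \cite{EM} says that these operators account for the idempotents of the center. We show that they account for all of it.

\begin{Thm}\label{T2}
Let $k=\C$ and $|q|<1$. Then every element of $Z(\cC)$ acts on every $Y\in\cC$ as a polynomial in the operators $\xi_i(w)|_Y$, where $i\in I$ and $w$ runs over the points at which they are regular.
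\end{Thm}

The proofs do not depend on the type of $\mathfrak g$. In particular we get a proof of the theorem of \cite{EM}, in its original elliptic form, without case analysis or computer calculations.

The appendix explains why the triangular decomposition of \cite{CP} holds with integer coefficients.

\section{The Center of a Category of Modules}

Let $U$ be a $k$-algebra, and let $\cC$ be a full subcategory of its finite dimensional modules, closed under direct sums and subquotients.

\begin{defn}
The {\it center} $Z(\cC)$ is the algebra of families $z=(z_X)_{X\in\cC}$, $z_X\in\End_U(X)$, commuting with all morphisms.
\end{defn}

This algebra is commutative. It is the inverse limit of its images in the algebras $\End(X)$, so it carries a linearly compact topology. Its idempotents correspond to the splittings $\cC=\cC_1\oplus\cC_2$, and it is the product of the centers of the blocks.

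\begin{lem}\label{l:image}
For $z\in Z(\cC)$, the operator $z_X$ lies in the image of $U$.
\end{lem}

\begin{proof}
If $e_1,\dots,e_n$ is a basis of $X$, then $z$ preserves the submodule $U(e_1,\dots,e_n)\subset X^n$.
\end{proof}

\section{Quantum Affine Algebras at an Arbitrary Parameter}

Let $\mathfrak g$ be a complex simple Lie algebra with Cartan matrix $(c_{ij})_{i,j\in I}$, coprime symmetrizing integers $d_i>0$, simple roots $\alpha_i$, fundamental weights $\omega_i$, weight lattice $P$ and highest root $\theta=\sum\theta_i\alpha_i$. We write $\mu=\sum\mu_i\omega_i$ for $\mu\in P$.

Let $\bU$ be the quantum affine algebra over $\mathbb Q(v)$, with Chevalley generators $E_i,F_i,K_i^{\pm1}$, $i\in I\cup\{0\}$, the relation $K_0\prod K_i^{\theta_i}=1$, and the coproduct used in \cite{EM}:
$$\Delta(E_i)=E_i\otimes K_i+1\otimes E_i,\qquad \Delta(F_i)=F_i\otimes1+K_i^{-1}\otimes F_i,\qquad \Delta(K_i)=K_i\otimes K_i .$$
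It is graded by weights in $P$, with $E_0$ of weight $-\theta$. Put $\cA=\Z[v^{\pm1}]$, and let $U_\cA$ be the $\cA$-subalgebra generated by the $K_i^{\pm1}$ and the divided powers $E_i^{(m)},F_i^{(m)}$. Fix an algebraically closed field $k$ and $q\in k^*$. Set $U=U_q(\widehat{\mathfrak g})=U_\cA\otimes_\cA k$, where $v\mapsto q$. As usual, $v_i=v^{d_i}$ and $q_i=q^{d_i}$.

From now on, $\cC$ is the category of finite dimensional $U$-modules of type {\bf 1}. These are the $P$-graded modules $X=\bigoplus X_\mu$ such that $K_i$ and Lusztig's elements $\left[\begin{smallmatrix}K_i;c\\ n\end{smallmatrix}\right]$ act on $X_\mu$ by $q_i^{\mu_i}$ and $\left[\begin{smallmatrix}\mu_i+c\\ n\end{smallmatrix}\right]_{q_i}$. The category $\cC$ is closed under subquotients, tensor products and duals. The set of weights of any $X\in\cC$ is invariant under the Weyl group. A module whose only weight is $0$ is a direct sum of trivial modules.

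Let $\hgt:P\to\frac12\Z$ be the linear form with $\hgt\alpha_i=1$. For $X\ne0$, let $\hgt X$ be the largest height of a weight of $X$. The {\it top} $X^\tp$ is the sum of the weight spaces of this height. We call $Y=Uy$ a {\it highest weight module} if $Y^\tp=ky$.

A {\it test ring} is a finite dimensional commutative local $k$-algebra. For a commutative $k$-algebra $R$ and $a\in R^*$, let $X(a)$ be $X\otimes R$, with $E_0^{(m)}$ and $F_0^{(m)}$ rescaled by $a^m$ and $a^{-m}$. If $R$ is a test ring, then $X(a)$ is again an object of $\cC$. Tensor products of such families are taken over $R$, and $Z(\cC)$ acts on them $R$-linearly. The formula for the square of the antipode gives
\begin{equation}\label{e:dd}
X^{**}\cong X(q^{p})
\end{equation}
for a nonzero integer $p$ depending only on $\mathfrak g$ (namely $|p|=2r^\vee h^\vee$ in the notation of \cite{EM}).

We will use the Drinfeld generators $x^\pm_{i,r}$, $h_{i,s}$ of $\bU$ \cite{Be,CP}. On $X(a)$ they are rescaled by $a^r$ and $a^s$. The $h_{i,s}$ and $K_j$ commute with each other, and
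\begin{gather}
[h_{j,s},x^\pm_{i,r}]=\pm\frac{[sc_{ji}]_{v_j}}{s}\,x^\pm_{i,r+s},\qquad
[x^+_{i,r},x^-_{j,s}]=\delta_{ij}\frac{\phi^+_{i,r+s}-\phi^-_{i,r+s}}{v_i-v_i^{-1}},\label{e:rel1}\\
x^\pm_{i,r+1}x^\pm_{i,s}-v_i^{\pm2}x^\pm_{i,s}x^\pm_{i,r+1}=v_i^{\pm2}x^\pm_{i,r}x^\pm_{i,s+1}-x^\pm_{i,s+1}x^\pm_{i,r}.\label{e:rel2}
\end{gather}
Here $\phi^\pm_{i,\mp r}=0$ for $r>0$, and
$$\sum_{r\ge0}\phi^\pm_{i,\pm r}u^r=K_i^{\pm1}\frac{\Lambda^\pm_i(v_i^{\mp1}u)}{\Lambda^\pm_i(v_i^{\pm1}u)},\qquad
\Lambda_i^\pm(u)=\sum_{n\ge0}\Lambda_{i,\pm n}u^n=\exp\Big(-\sum_{s>0}\frac{h_{i,\pm s}}{[s]_{v_i}}u^s\Big).$$
The elements $(x^\pm_{i,r})^{(m)}$ and $\Lambda_{i,n}$ lie in $U_\cA$ \cite{CP,BCP}. Thus the polynomial algebra
$$H=k[\Lambda_{i,n}:\ i\in I,\ n>0]$$
acts on the weight spaces of every $X\in\cC$.

\section{The Formal Group of Central Characters}

Let $R$ be a test ring with maximal ideal $\mathfrak m$. Let $\Div^+(R)$ be the monoid of monic polynomials in $R[w]$ with invertible constant term, and let $\Div(R)$ be its group of fractions. We write both additively, and denote the polynomial $w-a$ by $\pt a$. By Hensel's lemma,
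\begin{equation}\label{e:div}
\Div(R)=\bigoplus_{a\in k^*}\Div_a(R),\qquad \Div_a(R)=\Z\pt a\times\big(1+(w-a)^{-1}\mathfrak m[(w-a)^{-1}]\big).
\end{equation}
Rescaling the roots makes $\Div(R)$ a module over the group ring $\Z[k^*]=\Div(k)$. Put $\tau=\pt q$, and let $C(\tau)$ be the matrix whose entries are the Laurent polynomials
$$C_{ij}(\tau)=[c_{ij}]_{\tau^{d_i}}=\sum_nC_{ij,n}\tau^n .$$

\begin{defn}
Set $\cP^+(R)=\Div^+(R)^I$, $\cP(R)=\Div(R)^I$, $\cQ(R)=C(\tau)\cP(R)$, and
$$\Gamma(R)=\cP(R)/\cQ(R).$$
\end{defn}

Let $\varpi_i$ be the standard basis of $\cP(k)$ over $\Z[k^*]$, and let $A_i=C(\tau)\varpi_i$. Then $\cP(k)$ and $\cQ(k)$ are the $\ell$-weight and $\ell$-root lattices of \cite{CM2,JM}, and $A_i\pt a$ is the monomial $A_{i,a}$ of \cite{FR}. For $\pi\in\cP(k)$ and $D\in\Div(R)$ we have a product $\pi D\in\cP(R)$. The elements $A_iD$ generate $\cQ(R)$.

Consider also the group $G(R)=P\times(1+uR[[u]])^I$, written additively. We embed $\cP(R)$ in $G(R)$ by sending $D\in\cP^+(R)$ to
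$$\big(\wt D,\ (u^{\deg D_i}D_i(u^{-1}))_{i\in I}\big),\qquad\text{where }\wt D=\sum(\deg D_i)\,\omega_i .$$
Suppose that an $H$-stable subspace $T\subset X_\mu$ is an $R$-module, and that $\Lambda_i^+(u)$ acts on it by $\eta_i(u)\in1+uR[[u]]$. Then we say that $T$ {\it has $\ell$-weight} $(\mu,(\eta_i))\in G(R)$.

For a functor $F$ on test rings, let $\cO(F)$ be the algebra of maps $F(R)\to R$ natural in $R$, with the topology of pointwise convergence. The functors $\cP$ and $G$ are directed unions of finite $k$-schemes, so $\cO(\cP)$ and $\cO(G)$ are linearly compact. The algebra $\cO(\Gamma)$ is the closed subalgebra of $\cQ$-invariant functions in $\cO(\cP)$.

Here is the precise form of Theorem \ref{T1}.

\begin{thm}\label{t:main}
For each $z\in Z(\cC)$ there is a unique $f_z\in\cO(\Gamma)$ with the following property: if $X\in\cC$ and $T\subset X^\tp$ has $\ell$-weight $D\in\cP^+(R)$, then $z$ acts on $T$ by $f_z(D)$. The map $z\mapsto f_z$ is an isomorphism of topological algebras $Z(\cC)\to\cO(\Gamma)$.
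\end{thm}

The simple objects of $\cC$ are the modules $L(\pi)$, $\pi\in\cP^+(k)$, with one dimensional top of $\ell$-weight $\pi$ (see Section 4).

\begin{cor}\label{c:blocks}\hfill
\begin{enumerate}
\item $L(\pi)$ and $L(\pi')$ are in the same block if and only if $\pi-\pi'\in\cQ(k)$. The blocks are in bijection with $\Gamma(k)$.
\item The center of every block is $\cO(\Gamma^0)$, where $\Gamma^0(R)$ is the kernel of $\Gamma(R)\to\Gamma(k)$.
\item Let $k$ have characteristic zero. If $q$ is a root of unity and $\det C(q^s)\neq0$ for all $s\in\Z$, then $\cO(\Gamma^0)=k$. Otherwise $\cO(\Gamma^0)$ is the algebra $\prod_{n\ge0}(S^n\mathfrak c)^*$ of formal functions on an infinite dimensional vector space $\mathfrak c$.
\end{enumerate}
\end{cor}

\begin{proof}
We have $\Gamma=\Gamma(k)\times\Gamma^0$, so $\cO(\Gamma)$ is a product of copies of $\cO(\Gamma^0)$ indexed by $\Gamma(k)$. An idempotent of $\cO(\Gamma^0)$ is determined by its value at the unique $k$-point, so it is $0$ or $1$. Since $z$ acts on $L(\pi)$ by $f_z(\pi)$, this gives (a) and (b).

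In characteristic zero, the logarithm and \eqref{e:div} give $\Gamma^0(R)=\mathfrak c\otimes\mathfrak m$, where
\begin{equation}\label{e:lie}
\mathfrak c=\mathfrak d^I/C(\tau)\mathfrak d^I,\qquad \mathfrak d=\bigoplus_{a\in k^*}(w-a)^{-1}k[(w-a)^{-1}].
\end{equation}
The group $q^\Z$ permutes the summands of $\mathfrak d$ freely. So $\mathfrak c$ is an infinite direct sum of copies of the cokernel of $C(\tau)$ on $k[q^\Z]^I$, where $k[q^\Z]$ is the group algebra. If $q$ has finite order, this cokernel vanishes exactly when all $C(q^s)$ are invertible. If $q$ has infinite order, it has dimension $2\sum d_i$, because the extreme terms of $\det C(\tau)$ are $\tau^{\pm\sum d_i}$.
\end{proof}

\obs For $\mathfrak{sl}_{n+1}$ we have $\det C(\tau)=[n+1]_\tau$. So over $\C$ the blocks have center $\C$ exactly when $q^2$ has finite order prime to $n+1$. For any $\mathfrak g$, a relation $\sum_jb_jC_{ji}(q^s)=0$, $i\in I$, produces the central operator $\sum_jb_jh_{j,s}/[s]_{v_j}$, specialized at $v=q$. Similar elements were found by Damiani \cite{Da1} in the form without divided powers.

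\section{Drinfeld Currents and Highest Weight Spaces}

To handle divided powers we use the well known description of the rank one currents by Hall--Littlewood polynomials. Let $\cS_m$ be the ring of symmetric Laurent polynomials in $w_1,\dots,w_m$, over the base ring at hand. For a function $g(w)$, put $g^{[m]}=g(w_1)\cdots g(w_m)$. Let $U^\pm_\cA$ be the $\cA$-algebra generated by the $(x^\pm_{i,r})^{(m)}$. Let $U^0_\cA$ be generated by the $K_i^{\pm1}$, $\left[\begin{smallmatrix}K_i;c\\ n\end{smallmatrix}\right]$ and $\Lambda_{i,\pm n}$. Their images span subalgebras $U^\pm,U^0$ of $U$.

\begin{lem}\label{l:currents}
For $m\ge1$ there are $\cA$-linear maps $x_i^\pm:\cS_m\to U_\cA^\pm$, with values of weight $\pm m\alpha_i$, such that $x_i^\pm((w^r)^{[m]})$ is a unit times $(x^\pm_{i,r})^{(m)}$, and
\begin{equation}\label{e:comm}
\Lambda^+_j(u)\,x_i^\pm(f)=x_i^\pm\Big(f\prod_{b,n}(1-v^nw_bu)^{\pm C_{ji,n}}\Big)\Lambda^+_j(u).
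\end{equation}
The same formula holds for $\Lambda_j^-(u)$, with $w_b^{-1}$ in place of $w_b$.
\end{lem}

\begin{proof}
Put $\kappa=v_i^{\pm2}$. For a Laurent polynomial $g$ over $\mathbb Q(v)$, let $\sigma(g)$ be the sum of all permutations of $g\prod_{a<b}(w_a-\kappa^{-1}w_b)/(w_a-w_b)$. Let $N$ be spanned by the products $(w_a-\kappa w_{a+1})g$ with $g$ symmetric in $w_a,w_{a+1}$. Then $\sigma(N)=0$. Modulo $N$, every monomial is a combination of monomials $w_1^{r_1}\cdots w_m^{r_m}$ with $r_1\ge\dots\ge r_m$. Such a monomial is sent by $\sigma$ to a unit times $\prod_n[m_n]_{v_i}!\cdot P_r(w;\kappa^{-1})$, where $m_n$ is the multiplicity of $n$ in $r$. The Hall--Littlewood polynomials $P_r$ form an $\cA$-basis of $\cS_m$ \cite[III.2]{Mac}. Hence $\ker\sigma=N$.

By \eqref{e:rel2} we may therefore define
\begin{equation}\label{e:xdef}
x_i^\pm\big(\sigma(w_1^{r_1}\cdots w_m^{r_m})\big)=x^\pm_{i,r_1}\cdots x^\pm_{i,r_m}.
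\end{equation}
Then $x_i^\pm(P_r)$ is a unit times a product of divided powers. Since $\sigma$ is $\cS_m$-linear, \eqref{e:rel1} shows that the commutator with $h_{j,s}/[s]_{v_j}$ multiplies $f$ by $\pm C_{ji}(v^s)\sum_bw_b^s/s$. Exponentiating gives \eqref{e:comm}.
\end{proof}

The next proposition collects the known results that we use. We write $\gamma>0$ if $\gamma$ is a nonzero sum of simple roots, and we put $\mathbf J=\sum_{j,r}\bU x^+_{j,r}$.

\begin{prop}\label{p:known}\hfill
\begin{enumerate}
\item $U'_\cA=U_\cA^-U_\cA^0U_\cA^+$ is the subalgebra generated by $U^\pm_\cA$ and the $K_i^{\pm1}$. For $X\in\cC$, its image spans the image of $U$ in $\End(X)$.
\item Modulo $\mathbf J$, the product $(x^+_{i,0})^{(n)}(x^-_{i,1})^{(n)}$ is a unit of $\cA$ times $K_i^n\Lambda_{i,n}$.
\item $\Delta(h_{i,s})\in h_{i,s}\otimes1+1\otimes h_{i,s}+\sum_{\gamma>0}\bU_\gamma\otimes\bU_{-\gamma}$. Modulo $\mathbf J\otimes\bU$,
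$$\Delta(x^-_{i,r})\equiv x^-_{i,r}\otimes1+
\begin{cases}\sum_{s=0}^{r-1}\phi^+_{i,s}\otimes x^-_{i,r-s},& r>0,\\[2pt]
\sum_{s=0}^{-r}\phi^-_{i,-s}\otimes x^-_{i,r+s},& r\le0.\end{cases}$$
\item The $j$-th fundamental representation of $\bU$ is a finite dimensional simple module, with top vector $y$ of weight $\omega_j$ and $\Lambda_i^\pm(u)y=(1-u)^{\delta_{ij}}y$. It has a $U_\cA$-stable lattice that is free over $\cA$ and has top $\cA y$.
\end{enumerate}
\end{prop}

Part (a) is \cite[Proposition 6.1]{CP}; see the appendix. Part (b) follows from \cite[Lemma 5.1]{CP}. For (c), see \cite[Proposition 7.1]{Da2} and \cite[\S1.3]{JM}, where the opposite coproduct is used. Part (d) follows from \cite[Theorem 5.17]{Ka}, after a shift of the spectral parameter by a unit of $\cA$.

Part (c) has two consequences. First, the filtration of $X\otimes Y$ by the height in the first factor is $H$-stable, and $\Lambda_i^+(u)$ acts on the graded pieces as $\Lambda_i^+(u)\otimes\Lambda_i^+(u)$. The first step of this filtration is $X^\tp\otimes Y$. Second,
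\begin{equation}\label{e:proj}
\Delta(F)\in F\otimes1+\sum_{\gamma>0}U\otimes U_{-\gamma}\qquad\text{for all }F\in U^-.
\end{equation}
Indeed, over $\mathbb Q(v)$ this holds for $x^-_{i,0}$, and it is preserved by commutators with $h_{i,\pm1}$ and by products.

Let $N$ be a finite dimensional $P$-graded $H$-module. We write $N=\bigoplus_{\eta\in G(k)}N_\eta$ for the decomposition of its weight spaces into generalized eigenspaces, and we call the $\eta$ that occur the {\it $\ell$-weights of $N$}. The image $R_\eta$ of $H$ in $\End(N_\eta)$ is a test ring, and $N_\eta$ has a tautological $\ell$-weight $\tilde\eta\in G(R_\eta)$. The next lemma splits the currents according to their effect on $\ell$-weights. For transcendental $q$ this point of view appears in \cite{Yo}.

\begin{lem}\label{l:support}
Fix a sign, and let $N$ be a finite dimensional $P$-graded module over $U^0U^\pm$. Then $x_i^\pm:\cS_m\to\End(N)$ vanishes on an ideal $J$ of finite codimension. Let $R$ be a local factor of $\cS_m/J$, and let $D=\prod_b(w-w_b)\in\Div^+(R)$. The map
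$$R\otimes N_\eta\to N,\qquad f\otimes x\mapsto x_i^\pm(f)x,$$
is $H$-linear, if the source is given the $\ell$-weight $\tilde\eta\pm A_iD\in G(R\otimes R_\eta)$.
\end{lem}

\begin{proof}
Let $\cS'\subset\cS_m$ be generated by the coefficients of the two polynomials
$$\prod_b(1-q_iw_b^{e}u)(1-q_i^{-1}w_b^{e}u),\qquad e=\pm1 .$$
By \eqref{e:comm} with $j=i$, the kernel of $x_i^\pm$ is an $\cS'$-submodule of finite codimension. So it contains $J=J'\cS_m$ for an ideal $J'\subset\cS'$ of finite codimension. The $w_b^{\pm1}$ are integral over $\cS'$, so $\cS_m$ is finite over $\cS'$ and $J$ has finite codimension. The last assertion restates \eqref{e:comm}.
\end{proof}

\begin{lem}\label{l:top}
Let $X\in\cC$, and let $X_\lambda\ne0$ be a weight space contained in $X^\tp$.
\begin{enumerate}
\item Every element of $U$ of weight zero acts on $X_\lambda$ as an element of $H$. If $T\subset X_\lambda$ is $H$-stable, then $UT=U^-T$.
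\item On $X_\lambda$, the series $\Lambda^+_i(u)$ is a polynomial of degree $\lambda_i$ with invertible leading coefficient. Thus $\tilde\eta\in\cP^+(R_\eta)$ for every $\ell$-weight $\eta$ of $X^\tp$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Modulo an ideal of finite codimension, any element of $\cS_m$ is congruent to a polynomial divisible by $w_1\cdots w_m$. By Lemma \ref{l:support} and Proposition \ref{p:known}(a), it is thus enough to consider a weight zero element $b\in U'_\cA$ lying in the $\mathbb Q(v)$-algebra generated by the $K_i^{\pm1}$ and the $x^\pm_{i,r}$ with $r>0$. It acts on $X_\lambda$ through its component in $U^0_\cA$. By \eqref{e:rel1}, this component involves no $h_{i,s}$ with $s<0$, hence no $\Lambda_{i,n}$ with $n<0$. This proves the first claim. The second follows from the first and the triangular decomposition.

(b) Put $n=\lambda_i$. By Weyl group invariance, $n\ge0$, and $\lambda-m\alpha_i$ is not a weight for $m>n$. So $\Lambda_{i,m}$ kills $X_\lambda$ for $m>n$, by Proposition \ref{p:known}(b). The usual $\mathfrak{sl}_2$ identity shows that $(x^+_{i,-1})^{(n)}(x^-_{i,1})^{(n)}=1$ on $X_\lambda$, and that $(x^-_{i,0})^{(n)}(x^+_{i,0})^{(n)}=1$ on $X_{\lambda-n\alpha_i}$. Hence $(x^+_{i,0})^{(n)}(x^-_{i,1})^{(n)}$ is injective on $X_\lambda$, and so is $\Lambda_{i,n}$.
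\end{proof}

The classification of simple objects now follows as in \cite{CP}. By Lemma \ref{l:top}, a simple module has a one dimensional top, of some $\ell$-weight $\pi\in\cP^+(k)$. It is determined by $\pi$: if $y,y'$ are top vectors of two such modules, then $U(y,y')$ is the graph of an isomorphism. We denote it by $L(\pi)$. The module $V_j=L(\varpi_j)$ exists, as a constituent of the specialization of the lattice in Proposition \ref{p:known}(d).

Call $D\in\cP^+(R)$ {\it split} if $D=\sum_b\varpi_{i_b}\pt{a_b}$ with $a_b\in R^*$. Every $D$ becomes split over some test ring that is free over $R$. For split $D$, a {\it standard module} $M(D)$ is a tensor product of the $V_{i_b}(a_b)$, in any order. Its top is free of rank one over $R$ and has $\ell$-weight $D$. So $L(\pi)$ exists for all $\pi\in\cP^+(k)$, and it is a constituent of every $M(\pi)$. By Lemma \ref{l:support}, the $\ell$-weights of a highest weight module with top of $\ell$-weight $\pi$ lie in $\pi+\cQ(k)$. Since $\ell$-weights add in tensor products, the same holds for $M(\pi)$.

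For $\pi\in\cP^+(k)$ with $\pi_i=\sum_b\pt{a_b}$, put
$$\pi_i^\flat(w)=\prod_b(w-q_ia_b),\qquad \pi_i^\sharp(w)=\prod_b(q_iw-a_b),\qquad \psi_i^\pi=\pi_i^\sharp/\pi_i^\flat .$$
For the top vector $y$ of $V_j(a)$ and $g\in\cS_1$ we have
\begin{equation}\label{e:fund}
x_i^-(g)y=\delta_{ij}\,g(q_ia)F_iy .
\end{equation}
Indeed, over $\mathbb Q(v)$ both sides have the same image under every $x^+_{l,s}$, by \eqref{e:rel1}.

\begin{lem}\label{l:pass}
Let $y$ be the top vector of $L(\pi)$, and let $x$ be a vector in any $U$-module. Then for $f\in\cS_m$,
$$x_i^-\big(f\,(\pi_i^\flat)^{[m]}\big)(y\otimes x)=y\otimes x_i^-\big(f\,(\pi_i^\sharp)^{[m]}\big)x .$$
\end{lem}

\begin{proof}
First let $\pi=\varpi_j\pt a$. It is enough to prove the identity over $\cA[a^{\pm1}]$, in the tensor product of the lattice of Proposition \ref{p:known}(d) with the regular module $U_\cA$. This module is torsion free, so we may work over $\mathbb Q(v)$. Then \eqref{e:xdef} reduces the claim to $m=1$.

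The series $\sum_s\phi^\pm_{i,\pm s}w^{\mp s}$ act on $y$ by the expansions of $\psi_i^\pi$ at $\infty$ and at $0$. So Proposition \ref{p:known}(c) gives
$$x_i^-(g)(y\otimes x)=x_i^-(g)y\otimes x+y\otimes x_i^-(g')x .$$
Here $g'$ is the part of positive degree in the expansion of $g\psi_i^\pi$ at $\infty$, plus the part of nonpositive degree in its expansion at $0$. For $g=f\pi_i^\flat$, the first term vanishes by \eqref{e:fund}, and $g'=f\pi_i^\sharp$.

By induction on the number of factors, the identity holds for the top vector of $M(\pi)$. It passes to the subquotient $L(\pi)$.
\end{proof}

\begin{lem}\label{l:root}
Let $B_i=(\tau^{d_i}+\tau^{-d_i})\varpi_i$. Then $L(B_i-A_i)$ is a constituent of $V_i(q_i)\otimes V_i(q_i^{-1})$.
\end{lem}

\begin{proof}
By \eqref{e:fund}, the weight space $\omega_i-\alpha_i$ of $V_i(a)$ is spanned by $F_iy\neq0$, which has $\ell$-weight $\varpi_i\pt a-A_i\pt{q_ia}$. So the weight space $2\omega_i-\alpha_i$ of the tensor product is two dimensional, with $\ell$-weights $B_i-A_i\pt{q_i^2}$ and $B_i-A_i$. By Lemma \ref{l:pass} and \eqref{e:fund}, $x_i^-(g)$ kills $y\otimes y$ when $w-q_i^2$ divides $g$. So $U(y\otimes y)$ meets this weight space in at most a line, of $\ell$-weight $B_i-A_i\pt{q_i^2}$. Hence $B_i-A_i$ occurs in the top of the quotient by $U(y\otimes y)$.
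\end{proof}

\section{Proof of Theorem \ref{t:main}: Construction and Surjectivity}

The following lemma is a version in families of the lemma on generic tensor products in \cite[\S3]{EM}, and the argument is the one given there.

\begin{lem}\label{l:generic}
Let $L_1,\dots,L_n\in\cC$ be simple, let $X\in\cC$, and let $a_1,\dots,a_n$ be units of a test ring $R$. Then any $z\in Z(\cC)$ acts on $L_1(a_1)\otimes\dots\otimes L_n(a_n)\otimes X$ as $1\otimes z'$, for some $z'\in\End(X)\otimes R$. In particular, $z$ acts on a standard module by an element of $R$.
\end{lem}

\begin{proof}
The action of $z$ commutes with base change in $R$. So we may take for $R$ the finite dimensional quotients of $k[[\ep_1,\dots,\ep_n]]$, with $a_b\in k^*(1+\ep_b)$. Pass to the limit, and extend scalars to an algebraically closed field $K$ containing this ring. Then $z$ defines an endomorphism of a module over $K$, and the $a_b$ are algebraically independent over $k$. By induction, it suffices to show that $\End_U(L(a)\otimes N)=1\otimes\End_U(N)$ over $K$. Here $L\in\cC$ is simple, and $N$ is defined over an algebraically closed subfield $k'\supset k$ not containing $a$.

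For suitable duals $L',N'$ we have
$$\End_U(L(a)\otimes N)\cong\Hom_U\big(N\otimes N',(L'\otimes L)(a)\big).$$
The constituents of the source are modules $L(\pi)$ with $\pi\in\cP^+(k')$. Those of the target are modules $L(\pi\pt a)$ with $\pi\in\cP^+(k)$. So the image of a morphism has only the weight $0$, and it lies in the one dimensional space of invariants of the target. The dimension of the Hom space is therefore that of $\Hom_U(N\otimes N',K)=\End_U(N)$.
\end{proof}

Define $\pi^*$ by $L(\pi)^*\cong L(\pi^*)$.

\begin{lem}\label{l:cong}\hfill
\begin{enumerate}
\item We have $\pi+\pi^*\in\cQ(k)$ and $(\tau^p-1)\cP(k)\subset\cQ(k)$. The map $\cP^+(R)\to\Gamma(R)$ is surjective.
\item Let $f$ be a map from $\cP^+(R)$ to a set. Suppose that $f(\pi D+E)=f(\pi'D+E)$ for all $D\in\Div^+(R)$ and $E\in\cP^+(R)$, whenever $L(\pi')$ is a constituent of a standard module $M(\pi)$. Then $f$ factors through $\Gamma(R)$.
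\end{enumerate}
\end{lem}

\begin{proof}
(a) The trivial module is a constituent of $L(\pi)\otimes L(\pi)^*$, hence of the standard module $M(\pi)\otimes M(\pi^*)$. So $0\in\pi+\pi^*+\cQ(k)$. Using this twice, together with \eqref{e:dd}, gives the second claim. The third holds because $-\varpi_iD\equiv\varpi_i^*D$ modulo $\cQ(R)$.

(b) Write $E\sim E'$ if $f(E+E'')=f(E'+E'')$ for all $E''\in\cP^+(R)$. This is a congruence on the monoid $\cP^+(R)$. By the proof of (a), we have $\varpi_iD+\varpi_i^*D\sim0$. So the quotient monoid is a group, and the quotient map extends to $\cP(R)$. By Lemma \ref{l:root}, $B_iD\sim(B_i-A_i)D$. So the extended map kills all $A_iD$.
\end{proof}

\noindent{\bf Step 1: construction of $f_z$.} Let $D\in\cP^+(R)$. Form $M(D)$ over a test ring $R'\supset R$ that splits $D$. By Lemmas \ref{l:image} and \ref{l:top}(a), $z$ acts on $M(D)^\tp\cong R'$ as an element of $H$, hence as an element of $R$. Call this element $f_z(D)$.

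Suppose that $0\ne T\subset X^\tp$ has $\ell$-weight $D$, or has as $\ell$-weight the image of $D$ under a map of test rings. Then $T$ and $M(D)^\tp$ lie in the same weight space of the top of $X\oplus M(D)$. So $z$ acts on both as one and the same element of $H$. This shows that $f_z(D)$ is independent of the choices, is natural in $R$, and has the property stated in the theorem.

Let us check the hypothesis of Lemma \ref{l:cong}(b) for $f_z$. Enlarging $R$, we may assume that $D=\sum_b\pt{a_b}$ and that $E$ is split. The standard module $\bigotimes_bM(\pi)(a_b)\otimes M(E)$ has the subquotient $\bigotimes_bL(\pi')(a_b)\otimes M(E)$. Their tops are free of rank one, with $\ell$-weights $\pi D+E$ and $\pi'D+E$. By Lemma \ref{l:generic}, $z$ acts on both by the same element of $R$, as required.

Thus $f_z\in\cO(\Gamma)$. It is unique by Lemma \ref{l:cong}(a), and $z\mapsto f_z$ is a continuous homomorphism.

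\medskip
\noindent{\bf Step 2: surjectivity.} Let $f\in\cO(\Gamma)$. We first extend $f$ from $\cP$ to a $\cQ$-invariant function on $G$. Let $\mathcal D_\cP$ and $\mathcal D_G$ be the continuous duals of $\cO(\cP)$ and $\cO(G)$. They are commutative Hopf algebras. The map $\cP\to G$ is injective on points, so it is a closed embedding on each finite subscheme. Hence $\mathcal D_\cP$ is a Hopf subalgebra of $\mathcal D_G$.

Let $\mathfrak a\subset\mathcal D_\cP$ be the ideal generated by the image of the augmentation ideal under $C(\tau):\cP\to\cP$. The $\cQ$-invariant functions on $\cP$ and on $G$ are the linear forms on $\mathcal D_\cP/\mathfrak a$ and on $\mathcal D_G/\mathfrak a\mathcal D_G$. A commutative Hopf algebra over a field is faithfully flat over any Hopf subalgebra \cite[\S14.1]{Wa}. So the first of these spaces embeds in the second, and $f$ has an invariant extension $\tilde f\in\cO(G)$.

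For $X\in\cC$, let $z_X$ act on $X_\eta$ by $\tilde f(\tilde\eta)\in R_\eta$. The same rule defines an operator on any finite dimensional $P$-graded $H$-module. By the naturality of $\tilde f$, these operators commute with all graded $H$-linear maps. Apply this to the map of Lemma \ref{l:support}. On its source the operator is $\tilde f(\tilde\eta\pm A_iD)=1\otimes\tilde f(\tilde\eta)$. Hence $z_X$ commutes with all $x_i^\pm(g)$, and so with $U$. Thus $z\in Z(\cC)$, and $f_z=f$.

\section{Proof of Theorem \ref{t:main}: Injectivity}

We must show that a central element that kills all tops is zero. To test it on a module $X$, we tensor $X$ with a highest weight module $Y$ from the block of the trivial representation. This does not change the action of the central element, but it changes the action of $U^-$ in a way that we can prescribe. The next three lemmas make this precise.

\begin{lem}\label{l:trivial}
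If $\pi\in\cP^+(k)\cap\cQ(k)$, then any $z\in Z(\cC)$ acts on $L(\pi)\otimes X$ as $1\otimes z_X$.
\end{lem}

\begin{proof}
For any $\pi\in\cP^+(k)$, Lemma \ref{l:generic} shows that $z$ acts on $L(\pi)\otimes X$ as $1\otimes z^\pi$. The same lemma, applied to $M\otimes X$, shows that $z^\pi$ is the same for all constituents $L(\pi)$ of a standard module $M$. As in Step 1, it follows that $\pi\mapsto z^\pi$ satisfies the hypothesis of Lemma \ref{l:cong}(b) with $R=k$. So $z^\pi=z^0=z_X$ for $\pi\in\cQ(k)$.
\end{proof}

\begin{lem}\label{l:twist}
Let $X\in\cC$, and let $Y=Uy$ be a highest weight module with top of $\ell$-weight $\pi$. Let $K\supset k$ be algebraically closed, and let $t\in K\setminus k$. Then $y\otimes X(t)$ is a sum of generalized eigenspaces $N_\eta$ of $N=Y\otimes X(t)$. The projection $\pr:N\to X(t)$ along the other $N_\eta$ satisfies
$$\pr\circ\,x_i^-(f)=x_i^-\big(f\,(\psi_i^\pi)^{[m]}\big)\circ\pr,\qquad f\in\cS_m .$$
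The right side is defined because, on $X(t)$, the map $x_i^-$ vanishes on an ideal modulo which $(\pi_i^\flat)^{[m]}$ is invertible.
\end{lem}

\begin{proof}
Call the part of an element of $\cP(K)$ that is supported on $k^*$ its {\it constant part}. An $\ell$-weight of $N$ is the sum of an $\ell$-weight of $Y$, which is its constant part, and of an element supported on $tk^*$. The constant part is $\pi$ on the $H$-submodule $y\otimes X(t)$, and it has smaller height on the quotient. This proves the first claim.

By Lemma \ref{l:support}, $U^-$ cannot increase the height of the constant part. So $N'=\ker\pr$ is stable under $U^0U^-$. Let $\rho(f)$ be the operator by which $x_i^-(f)$ acts on $N/N'\cong X(t)$. The map $Y\to L(\pi)$ induces an isomorphism on $N/N'$. So Lemma \ref{l:pass} gives
\begin{equation}\label{e:rho}
\rho\big(f\,(\pi_i^\flat)^{[m]}\big)=x_i^-\big(f\,(\pi_i^\sharp)^{[m]}\big)\big|_{X(t)} .
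\end{equation}
Apply Lemma \ref{l:support} over $K$ to $N/N'$ and to $X(t)$, with a common ideal $J$. In each of these two modules, all $\ell$-weights have the same constant part. A local factor of $\cS_m/J$ whose divisor contains a point of $k^*$ would change the constant part, so it acts by zero. After enlarging $J$ to remove these factors, $(\pi_i^\flat)^{[m]}$ is invertible modulo $J$. Now \eqref{e:rho} gives the formula.
\end{proof}

For constants $c_i\in k$ and $\beta=\sum n_i\alpha_i$ with $n_i\ge0$, put $c^\beta=\prod c_i^{n_i}$.

\begin{lem}\label{l:choice}
Let $0\ne X\in\cC$, and let $g\in k[w]$ with $g(0)\neq0$. There exist a highest weight module $Y=Uy$ with top of $\ell$-weight $\pi\in\cQ(k)$, and constants $c_i\in k$, such that:
\begin{enumerate}
\item each $\psi_i^\pi$ is regular at the zeros of $g$, and $\psi_i^\pi\equiv c_i$ modulo $g$;
\item if $F\in U^-$ has weight $-\beta\neq0$ and $Fy=0$, then $c^\beta F$ kills $X^\tp$.
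\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $q$ has infinite order. We arrange that all $c_i=0$, so that (b) is automatic. The string $\sum_{s=0}^{n-1}\varpi_i\pt{aq_i^{2s+1}}$ contributes the factor $q_i^n(w-a)/(w-aq_i^{2n})$ to $\psi_i$. Let $\pi_0$ be the sum of these strings over all $i$ and all zeros $a$ of $g$, counted with multiplicity. For large $n$, each $\psi_i^{\pi_0}$ is regular at the zeros of $g$ and vanishes modulo $g$. Put $\pi=\pi_0+\tau^{pl}\pi_0^*$. This lies in $\cQ(k)$ by Lemma \ref{l:cong}(a). For large $l$, the second summand creates no poles at the zeros of $g$. Take $Y=L(\pi)$.

Now let $q$ have finite order $l$. Write $X^\tp=\bigoplus_\eta X_\eta$, so that $\tilde\eta\in\cP^+(R_\eta)$. Any element of $\Div^+(R)$ divides, as a polynomial, an element of $\Div^+(k)$: take the minimal polynomial over $k$ of $w$ in the corresponding quotient of $R[w]$. So there is $\pi_0\in\cP^+(k)$ with $\pi_0-\tilde\eta\in\cP^+(R_\eta)$ for all $\eta$. Put
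$$\pi=(1+\tau+\dots+\tau^{l-1})(\pi_0+\pi_0^*)\in\cQ(k).$$
Since $\tau\pi=\pi$, each $\psi_i^\pi$ is constant. This gives (a).

Form $M(\pi-\tilde\eta)$ over a test ring that is free over $R_\eta$, and let
$$M_\eta=M(\pi-\tilde\eta)\otimes_{R_\eta}X_\eta^*,$$
with $U$ acting on the first factor. The top of $M_\eta$ contains $X_\eta^*$, with $\ell$-weight $\pi-\tilde\eta$. Let $y\in\bigoplus_\eta X\otimes M_\eta$ be the sum of the canonical elements $\sum_se_s\otimes e_s^*\in X_\eta\otimes X_\eta^*$. The two actions of $R_\eta$ agree on the canonical element. So $y$ is an $H$-eigenvector of $\ell$-weight $\pi$ in the top of the direct sum, and $Y=Uy$ is a highest weight module. If $F\in U^-$ kills $y$, then \eqref{e:proj} gives $\sum_sFe_s\otimes e_s^*=0$ for each $\eta$. So $F$ kills $X^\tp$, which gives (b).
\end{proof}

\noindent{\bf Step 3: injectivity.} Suppose that $f_z=0$ and $z\ne0$. By Lemma \ref{l:top}(b), $z$ kills the top of every module. Hence
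$$\delta=\min\{\hgt X-\hgt\mu:\ X\in\cC,\ zX_\mu\neq0\}$$
is positive. Fix $X$ and $x\in X_\mu$ that attain this minimum, with $zx\ne0$. Let $(e_s)$ be a basis of $X^\tp$ consisting of weight vectors.

Only finitely many of the maps $x_i^-:\cS_m\to\End(X)$ are nonzero. Choose ideals $J$ for them as in Lemma \ref{l:support}. Then choose $g\in k[w]$, with $g(0)\neq0$, such that all $g(w_b)$ vanish in each of the finite dimensional rings $k[w_1^{\pm1},\dots,w_m^{\pm1}]/(J)$. Take $Y$, $\pi$ and $c_i$ from Lemma \ref{l:choice}. Since these rings contain $\cS_m/J$, we have
\begin{equation}\label{e:const}
(\psi_i^\pi)^{[m]}=c_i^m\quad\text{in }\cS_m/J .
\end{equation}

Put $t=1+\ep$, and consider $X(t)$ and $N=Y\otimes X(t)$ over $k[[\ep]]$. They are inverse limits of objects of $\cC$, so $z$ acts on them. Let $z(\ep)\in\End(X)[[\ep]]$ be its action on $X(t)$. We apply Lemma \ref{l:twist} with $K$ the algebraic closure of $k((\ep))$. Since $z$ commutes with $H$, it preserves $y\otimes X(t)$. This subspace maps injectively to $L(\pi)\otimes X(t)$. So Lemma \ref{l:trivial} gives
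$$z(y\otimes x)=y\otimes z(\ep)x .$$

Let $N_0\subset N$ be the $k[[\ep]]$-span of $U^-(y\otimes X^\tp)$. It is the submodule generated by the top. All weights of $N/(N_0+\ep^nN)\in\cC$ have height less than $\hgt Y+\hgt X$, while $y\otimes x$ has height $\hgt Y+\hgt X-\delta$. By the minimality of $\delta$, the element $z$ kills the image of $y\otimes x$ in this quotient. This holds for every $n$, so $z(y\otimes x)\in N_0$. Therefore
\begin{equation}\label{e:key}
y\otimes z(\ep)x=\sum_sF_s(\ep)(y\otimes e_s),
\end{equation}
where $F_s(\ep)\in U^-\otimes k[[\ep]]$ has weight $-\beta_s$, and $\hgt\beta_s=\delta>0$.

We use \eqref{e:key} in two ways. First, project it to $Y\otimes X^\tp[[\ep]]$ along the other weight spaces of $X$. By \eqref{e:proj} we get $\sum_sF_s(\ep)y\otimes e_s=0$. So $F_s(0)y=0$ for all $s$, and Lemma \ref{l:choice}(b) gives
\begin{equation}\label{e:zero}
c^{\beta_s}F_s(0)e_s=0 .
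\end{equation}

Second, apply $\pr$ to it. By Lemma \ref{l:twist}, each generator $x_i^-(f)$ occurring in $F_s(\ep)$ is replaced by the operator $x_i^-(f(\psi_i^\pi)^{[m]})$ on $X(t)$. In terms of the action on $X$, this operator is
$$x_i^-\Big(f(tw_1,\dots,tw_m)\prod_b\psi_i^\pi(tw_b)\Big).$$
The argument lies in $(\cS_m/J)[[\ep]]$, because $\psi_i^\pi$ is regular at the zeros of $g$. By \eqref{e:const}, the value of the operator at $\ep=0$ is $c_i^mx_i^-(f)$. Setting $\ep=0$, we obtain
$$zx=\sum_sc^{\beta_s}F_s(0)e_s .$$
By \eqref{e:zero} this is zero, which is a contradiction.

Thus $z\mapsto f_z$ is a continuous bijection of linearly compact algebras, hence a homeomorphism. The proof of Theorem \ref{t:main} is complete. \qed

\section{The Elliptic Central Operators}

In this section $k=\C$ and $|q|<1$. We use the following facts from \cite[\S\S3, 5]{EM}. The R-matrix satisfies
$$R^{21}_{Y,V_i}(w^{-1})R_{V_i,Y}(w)=1\otimes\xi_i(w)|_Y,$$
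where $\xi_i(w)$ is an endomorphism of the identity functor whose coefficients are elliptic functions of $w\in\C^*$. It is multiplicative on tensor products, and $\xi_i(w)|_{Y(a)}=\xi_i(w/a)|_Y$. The last identity also holds when $a$ is a unit of a test ring, since the universal R-matrix is invariant under simultaneous shifts of both factors. Finally, the computation of \cite{FR}, recalled in \cite[\S5]{EM}, shows that $\xi_i(w)|_{V_j}$ is a nonzero constant times $f_{ij}(w)f_{ij}(w^{-1})$, where
\begin{equation}\label{e:f}
f_{ij}(w)=\exp\Big(\sum_{s>0}n_{ij}(q^s)\frac{w^s}{s}\Big),\qquad n_{ij}(\tau)=(\tau^{d_i}-\tau^{-d_i})\big(C(\tau)^{-1}\big)_{ij}.
\end{equation}

The Laurent coefficients of $\xi_i(w)$ at any point belong to $Z(\cC)$. Let $\xi_i(w;D)$ be the $R$-valued meromorphic function by which $\xi_i(w)$ acts on tops of $\ell$-weight $D\in\cP^+(R)$. It is invertible and multiplicative in $D$, so it is defined for all $D\in\cP(R)$.

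\begin{prop}\label{p:sep}
Let $R$ be a test ring and $D\in\cP(R)$. If $\xi_i(w;D)=1$ for all $i$, then $D\in\cQ(R)$.
\end{prop}

\begin{proof}
The group $\Div_a(R)$ in \eqref{e:div} is $R((w-a))^*/R[[w-a]]^*$. So an invertible $R$-valued meromorphic function has a divisor in $\widehat\Div(R)=\prod_a\Div_a(R)$. This group is torsion free, since we are in characteristic zero.

By Lemma \ref{l:cong}(a), the matrix $(\tau^p-1)C(\tau)^{-1}$ has entries in $\Z[\tau^{\pm1}]$. So $C(\tau)^{-1}$ has expansions $C^+$ over $\Z((\tau))$ and $C^-$ over $\Z((\tau^{-1}))$, with bounded coefficients. They are exchanged by $\tau\mapsto\tau^{-1}$. Let $\sum_ln_{ij,l}\tau^l$ be the expansion of $n_{ij}$ in $\Z((\tau))$. Then \eqref{e:f} gives $f_{ij}(w)=\prod_l(1-q^lw)^{-n_{ij,l}}$. It follows that the divisor of $\xi_i(w;D)$ is
$$-(\tau^{d_i}-\tau^{-d_i})E_i,\qquad\text{where }E=C^+D-C^-D\in\widehat\Div(R)^I .$$
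Indeed, for $D=\varpi_j\pt a$ this is read off from the product. The general case follows by additivity, after enlarging $R$. Therefore we have
$$C(\tau)E=0,\qquad \tau^{2d_i}E_i=E_i\quad(i\in I).$$

We claim that $E=0$. Since $\widehat\Div(R)$ is torsion free, we may tensor with $\C$ over $\Z$. A power of $\tau$ fixes $E$, so we may assume that $\tau E=\zeta E$ for some $\zeta\in\C^*$. Then $E_i=0$ outside $I'=\{i:\zeta^{2d_i}=1\}$. For $i,j\in I'$ we have
$$C_{ij}(\zeta)=\zeta^{-d_i}\,\zeta^{d_ic_{ij}}\,c_{ij}.$$
The signs $\zeta^{d_ic_{ij}}$ are symmetric in $i,j$, and they equal $1$ for $i=j$. The Dynkin diagram has no cycles, so the matrix $(\zeta^{d_ic_{ij}}c_{ij})_{i,j\in I'}$ is conjugate to $(c_{ij})_{i,j\in I'}$ by a diagonal matrix of signs. Hence $(C_{ij}(\zeta))_{i,j\in I'}$ is invertible, and $E=0$.

Thus $C^+D=C^-D$. This divisor is supported on finitely many orbits of $q^\Z$, and its support in each orbit is bounded in both directions. So it lies in $\cP(R)$, and $D=C(\tau)C^+D\in\cQ(R)$.
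\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\bar Z$ be the image of $Z(\cC)$ in $\End(Y)$. Let $\bar Z'$ be the subalgebra generated by the regular values of the $\xi_i(w)|_Y$, or equivalently by their Laurent coefficients. Put $R=\C[\ep]/(\ep^2)$. By Theorem \ref{t:main} and \eqref{e:lie}, every homomorphism $\bar Z\to R$ is evaluation at a point of $\Gamma(R)$. By Proposition \ref{p:sep}, two such homomorphisms that agree on $\bar Z'$ are equal. So $\bar Z'$ separates the points and the tangent vectors of the finite scheme $\operatorname{Spec}\bar Z$. Hence $\bar Z'=\bar Z$.
\end{proof}

\obs Corollary \ref{c:blocks}(a) and the case $R=\C$ of Proposition \ref{p:sep} show that simple objects with the same elliptic central character lie in the same block. This is the main theorem of \cite{EM}.

\appendix
\section*{Appendix}

\section{The Triangular Decomposition over $\Z[v^{\pm1}]$}

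In \cite{CP} the base ring is $\C[v^{\pm1}]$, which is enough for $k$ of characteristic zero. Over $\cA$, Proposition \ref{p:known}(a) follows from the rank one case of \cite[Theorem 2]{BCP}. That theorem gives an $\cA$-basis of the algebra generated by the $E_0^{(m)},E_1^{(m)}$ for $\widehat{\mathfrak{sl}}_2$. Up to powers of $K$, the basis consists of ordered products of three kinds of factors: divided powers of the $x^+_r$ with $r\ge0$, coefficients of $\Lambda^+(u)^{-1}$, and divided powers of the $x_s^-$ with $s>0$. The order can be reversed, by an anti-automorphism that inverts $v$ and fixes the $x_r^\pm$. We apply this to the copy of $\widehat{\mathfrak{sl}}_2$ at the node $i$.

Let $\Omega$ be the anti-automorphism with $x^\pm_{i,r}\mapsto x^\mp_{i,-r}$, $h_{i,s}\mapsto h_{i,-s}$, $K_i\mapsto K_i^{-1}$ and $v\mapsto v^{-1}$. The theorem and $\Omega$ show that $U^0_\cA$ lies in the algebra generated by $U_\cA^\pm$ and the $K_i^{\pm1}$. By \eqref{e:comm}, $U^0_\cA U^\pm_\cA=U^\pm_\cA U^0_\cA$. Next,
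$$(x^+_{i,r})^{(m)}(x^-_{i,s})^{(n)}\in U^-_\cA U^0_\cA U^+_\cA .$$
For $r+s=0$ this is the usual $\mathfrak{sl}_2$ identity. For $r+s>0$, the automorphism $x^\pm_{i,l}\mapsto x^\pm_{i,l\mp r}$ reduces it to $r=0$, where the theorem applies. For $r+s<0$, apply $\Omega$. By \eqref{e:rel1}, all terms other than $(x^-_{i,s})^{(n)}(x^+_{i,r})^{(m)}$ have smaller total degree in the $x^\pm$. Also, $x^+_{i,r}$ commutes with $x^-_{j,s}$ for $i\neq j$. Induction on the total degree now shows that $U'_\cA$ is a subalgebra.

Finally, let $\alpha_i$ be a long simple root, and let $\sigma$ be an element of the finite Weyl group with $\sigma\alpha_i=\theta$. By the braid group definition of the Drinfeld generators \cite{Be}, Lusztig's automorphism $T_\sigma$ takes $K_i^{-1}x^-_{i,1}$ and $x^+_{i,-1}K_i$ to $E_0$ and $F_0$, up to signs. On $X\in\cC$, this automorphism is conjugation by an operator built from weight projections and the $E_j^{(m)},F_j^{(m)}$ with $j\in I$ \cite[Chapter 41]{Lu}. So $E_0^{(m)}$ and $F_0^{(m)}$ act through the span of the image of $U'_\cA$.

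\end{document}
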